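\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\linj}{\mathrm{el}}
\newcommand{\comm}{\mathrm{c}}
\DeclareMathOperator{\sspp}{span}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Rank, Lifting and the Kirchberg Conjecture]{Rank, Lifting and the Kirchberg Conjecture for Operator Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kavruk, Paulsen, Todorov and Tomforde showed that the Kirchberg conjecture amounts to the equality of the minimal and commuting tensor squares of every operator system with the local lifting property. The conjecture is now known to be false. We determine the size of its failure up to a logarithmic factor: on tensors of rank $n$, the largest ratio of the two norms lies between $c\sqrt n/(\log n)^{3/2}$ and $\sqrt n$. We then show that part of the conjecture survives for the operator system spanned by $n$ free unitaries $g_i$. If the $b_i$ are contractions and $\sum g_i\otimes b_i$ has commuting norm $n$, then its el norm is at least $(n/2)^{2/3}$. We give examples in which it is $O(n^{3/4})$.
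\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the operator system form of the Kirchberg conjecture (KC), which was found by Kavruk, Paulsen, Todorov and Tomforde \cite[Theorem 9.1]{kptt2}. They proved that KC holds if and only if every operator system $\cl S$ with the local lifting property (OSLLP) is $(\linj,\comm)$-nuclear, and if and only if $\cl S\otimes_{\min}\cl S=\cl S\otimes_{\comm}\cl S$ for every such $\cl S$. They also showed that it is enough to consider the operator systems $\cl S_n$ spanned by $n$ free unitaries.

By the theorem of Ji, Natarajan, Vidick, Wright and Yuen \cite{mip}, all of these statements are false. Work of Kavruk \cite{ka} shows that they fail already for $\cl S_2$, and Roydor \cite{ro} has recently shown that they fail for every separable non-nuclear C*-algebra with the lifting property. These results say that two norms differ. Our aim is to find out by how much.

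We measure the failure by the largest value $\Lambda(n)$ of $\|z\|_{\comm}/\|z\|_{\min}$, where $\cl S$ has the OSLLP and $z\in\cl S\otimes\cl S$ has rank at most $n$. Thus KC asserts that $\Lambda(n)=1$ for all $n$. In Section \ref{s_main} we prove that
\[
c\,\frac{\sqrt n}{(\log n)^{3/2}}\le \Lambda(n)\le\sqrt n .
\]
The lower bound is attained in $C^*(F_\infty)$. With a somewhat larger loss, it is attained by operator systems with the OSLLP that have dimension at most $n$.

The model for this question is the corresponding ratio for $\cl B(H)\otimes\cl B(H)$, which has order $\sqrt n$ by the work of Junge and Pisier \cite{jp} and Valette \cite{va}. The closest earlier technique is the operator amplification of Jeronimo, Mittal, Roy and Wigderson \cite{jmrw}. Applied to the tensor in Lemma \ref{l_gap} below, it would give $\Lambda(n)\ge n^{1/2-o(1)}$. To bring the loss down to a logarithm we use a different construction, in which signed terms cancel. It is given in Section \ref{s_rank}.

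In Section \ref{s_sn} we turn to $\cl S_n$, which behaves differently. We prove that
\[
\|z\|_{\comm}^4\le 4n^2\,\|z\|_{\linj}^3
\]
whenever $z=\sum_{i=1}^n g_i\otimes b_i$ and the $b_i$ are contractions in an arbitrary operator system. Suppose that $\|z\|_{\comm}=n$. Then KC would give $\|z\|_{\linj}=n$, while the general estimate in terms of rank gives only $\|z\|_{\linj}\ge\sqrt n$. Our inequality gives $\|z\|_{\linj}\ge (n/2)^{2/3}$, and we construct examples with $\|z\|_{\linj}\le Cn^{3/4}$.

Two gaps remain. We have not been able to remove the logarithm from the estimate for $\Lambda(n)$, or to locate the exponent for $\cl S_n$ between $2/3$ and $3/4$.

\section{Preliminaries}\label{s_prel}

We begin by fixing notation and collecting the results that we shall quote. All C*-algebras are unital, and ``ucp'' stands for ``unital completely positive''. An undecorated $\otimes$ between operator systems is the algebraic tensor product. The {\bf rank} of a tensor is the least number of elementary tensors whose sum it is. In a tensor product of algebras, rank is subadditive and submultiplicative.

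We use the operator system tensor products $\min\le\linj\le\comm\le\max$ of \cite{kptt}. Each of them is functorial, so a tensor product of ucp maps is contractive for each of the associated norms, and $\min$ is injective. An operator system has the {\bf OSLLP} if every ucp map from it into a quotient C*-algebra has a completely positive lifting on each finite dimensional operator subsystem. The lifting may be taken unital \cite[Remark 8.3]{kptt2}. We write $g_1,\dots,g_n$ for the generators of the free group $F_n$, and set
\[
\cl S_n=\sspp\{1,g_i,g_i^*:1\le i\le n\}\subseteq C^*(F_n).
\]
The four parts of the next lemma are, respectively, Lemma 2.5, Theorems 8.1 and 8.5, Theorem 6.7 and Proposition 9.7 of \cite{kptt2}.

\begin{lemma}\label{l_facts}
Let $\cl S$ and $\cl T$ be operator systems.
\begin{enumerate}
\item $\cl S\otimes_{\comm}\cl T$ is an operator subsystem of $C^*_u(\cl S)\otimes_{\max}C^*_u(\cl T)$. If one factor is a C*-algebra, then $\comm=\max$.
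\item $\cl T$ has the OSLLP if and only if $\cl T\otimes_{\min}\cl B(H)=\cl T\otimes_{\max}\cl B(H)$ for every $H$. In this case $\cl S\otimes_{\linj}\cl T=\cl S\otimes_{\min}\cl T$.
\item If $\cl S$ has the weak expectation property (WEP), then $\cl S\otimes_{\linj}\cl T=\cl S\otimes_{\max}\cl T$.
\item For any contractions $v_1,\dots,v_n\in\cl T$ there is a ucp map $\cl S_n\to\cl T$ sending $g_i$ to $v_i$.
\end{enumerate}
\end{lemma}

Kirchberg proved that $C^*(F)\otimes_{\min}\cl B(H)=C^*(F)\otimes_{\max}\cl B(H)$ for every free group $F$ (see \cite[Theorem 7.4]{kptt2}). By (2), it follows that $M_K(C^*(F))$ has the OSLLP for every $K$.

\begin{defn}
We let $\Lambda(n)$ be the supremum of $\|z\|_{\comm}/\|z\|_{\min}$ over all operator systems $\cl S$ with the OSLLP and all non-zero $z\in\cl S\otimes\cl S$ of rank at most $n$. We let $\Lambda_0(n)$ be the same supremum, restricted to those $\cl S$ with $\dim\cl S\le n$.
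\end{defn}

By Lemma \ref{l_facts}(2), we may replace $\min$ by $\linj$ in this definition. Hence $\Lambda$ and $\Lambda_0$ also measure the failure of $(\linj,\comm)$-nuclearity.

The following upper bound needs no lifting hypothesis. For $\cl B(H)\otimes\cl B(H)$ it appears in \cite{jp}.

\begin{prop}\label{p_upper}
If $\cl S$ and $\cl T$ are operator systems and $z\in\cl S\otimes\cl T$ has rank $n$, then $\|z\|_{\comm}\le\sqrt n\,\|z\|_{\min}$.
\end{prop}

\begin{proof}
By Lemma \ref{l_facts}(1), we may assume that $\cl S$ and $\cl T$ act on a Hilbert space $H$, that they commute, and that $\|\sum a_i\otimes b_i\|_{\comm}=\|\sum a_ib_i\|$. Fix unit vectors $\xi,\eta\in H$.

Two positive semidefinite forms on a finite dimensional space have a common orthogonal basis. We can therefore write $z=\sum_{i=1}^n a_i\otimes b_i$ in such a way that both $(a_i\xi)_i$ and $(a_i^*\eta)_i$ are orthogonal families. Set
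\[
\alpha_i=\|a_i\xi\|\,\|b_i\xi\|,\qquad \beta_i=\|a_i^*\eta\|\,\|b_i^*\eta\|.
\]
Applying $z$ to $\xi\otimes\xi$ and $z^*$ to $\eta\otimes\eta$, we see that $\sum\alpha_i^2$ and $\sum\beta_i^2$ are at most $\|z\|_{\min}^2$. Since $a_i$ and $b_i$ commute, $|\langle a_ib_i\xi,\eta\rangle|$ is bounded both by $\|b_i\xi\|\|a_i^*\eta\|$ and by $\|a_i\xi\|\|b_i^*\eta\|$. Thus
\[
\Big|\sum_i\langle a_ib_i\xi,\eta\rangle\Big|\le\sum_i\sqrt{\alpha_i\beta_i}
\le\sqrt n\Big(\sum_i\alpha_i\beta_i\Big)^{1/2}\le\sqrt n\,\|z\|_{\min}.\qedhere
\]
\end{proof}

Complex conjugation of the scalar coefficients extends to a conjugate linear $*$-automorphism $a\mapsto\bar a$ of $M_K(C^*(F))$. If this algebra acts on $H$, then letting $a\otimes\bar b$ act by
\begin{equation}\label{eq_action}
h\longmapsto ahb^*
\end{equation}
on the Hilbert--Schmidt operators gives a representation that is contractive for the minimal norm. If instead the algebra is mapped into a tracial von Neumann algebra $(\cl M,\tau)$, then the same formula gives a representation on $L^2(\cl M,\tau)$ that is contractive for the maximal norm.

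Finally, let $P\in M_K\otimes M_K$ be the projection onto the line spanned by $\sum_i e_i\otimes e_i$. Note that $(U\otimes\bar U)P=P$ for every unitary $U$. We need the following estimate from the appendix of \cite{pqe}, which is a non-asymptotic version of a theorem of Hastings.

\begin{thm}[Pisier]\label{th_qe}
There is a numerical constant $C_0\ge1$ such that, for all $K$ and $d$, independent Haar distributed unitaries $U_1,\dots,U_d\in M_K$ satisfy
\[
\bb E\,\Big\|\frac1d\sum_{i=1}^dU_i\otimes\bar U_i-P\Big\|\le\frac{C_0}{\sqrt d}.
\]
\end{thm}

\section{Amenable Traces and a Gap Between the Norms}

Kirchberg \cite{ki} showed that KC is equivalent to a positive answer to Connes' embedding problem. By \cite{mip}, there is a $\mathrm{II}_1$ factor $(\cl M,\tau)$ with separable predual that does not embed into a tracial ultraproduct of matrix algebras. We fix such a factor, and in this section we extract from it a tensor of a convenient form.

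We use Kirchberg's characterization of amenable traces \cite[Theorem 6.2.7]{bo}. Suppose that $\sigma$ is a tracial state on $C^*(F)$ and that $a\otimes\bar b\mapsto\sigma(ab^*)$ is continuous for the minimal norm. Then there is a net of ucp maps from $C^*(F)$ into matrix algebras which is asymptotically multiplicative in the normalized Hilbert--Schmidt norm, and along which the normalized traces converge to $\sigma$.

\begin{lemma}\label{l_gap}
There exist integers $m,\ell\ge1$ and $N\ge2$, a number $0<\theta<1$ and a unital $*$-homomorphism $\pi:C^*(F_m)\to\cl M$ with the following property. For every $k\ge1$, setting $K=N^k$, there are contractions $a_1,\dots,a_K\in C^*(F_m)$ such that:
\begin{enumerate}
\item each $a_i$ is a linear combination of words of length at most $k\ell$;
\item each $\pi(a_i)$ is unitary;
\item $\big\|\frac1K\sum_i a_i\otimes\bar a_i\big\|_{\min}\le\theta^k$.
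\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat $k=1$, since we may then take all $k$-fold products. Let $F$ be the free group on the set of unitaries of $\cl M$, and let $\pi:C^*(F)\to\cl M$ be the natural map. Then $\pi(\bb C[F])=\cl M$. Let $\cl U$ be the set of contractions $a\in\bb C[F]$ for which $\pi(a)$ is unitary. A finite subset of $\cl U$ involves only finitely many generators, so it suffices to find a finite set $\cl F\subseteq\cl U$ with
\[
\Big\|\sum_{a\in\cl F}a\otimes\bar a\Big\|_{\min}<|\cl F|.
\]
Such a set necessarily has at least two elements.

Suppose that there is no such set. Let $\cl F\subseteq\cl U$ be finite with $1\in\cl F$, let $t$ be the above sum, and choose a state $\omega$ of $C^*(F)\otimes_{\min}C^*(F)$ with $\omega(t^*t)=|\cl F|^2$. Each of the $|\cl F|^2$ contractions in the expansion of $t^*t$ has value $1$, so $\omega(a\otimes\bar a)=1$ for $a\in\cl F$. By weak* compactness, there is a single state $\omega$ with $\omega(a\otimes\bar a)=1$ for all $a\in\cl U$.

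In particular, the GNS vector of $\omega$ is fixed by $g\otimes g$ for every $g\in F$. It follows that $\sigma(a)=\omega(a\otimes1)$ is a tracial state and that $\omega(a\otimes\bar b)=\sigma(ab^*)$.

Let $y\in\bb C[F]$ be a contraction with $\pi(y)=0$. Then $a=1-y^*y$ belongs to $\cl U$, so $1=\sigma(a^2)\le\sigma(a)$. Hence $\sigma(y^*y)=0$, and so $\sigma(y)=0$. The restriction of $\sigma$ to $\bb C[F]$ therefore descends to a tracial state on $\cl M$. A $\mathrm{II}_1$ factor has only one tracial state, and thus $\sigma=\tau\circ\pi$.

Now apply the characterization quoted above, and restrict the resulting maps to a separable C*-subalgebra whose image under $\pi$ is weakly dense in $\cl M$. This gives a trace preserving embedding of $\cl M$ into an ultraproduct of matrix algebras, contrary to our choice of $\cl M$.
\end{proof}

The objects $m,\ell,N,\theta$ and $\pi$ are fixed for the rest of the paper.

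\section{Reduction of Rank}\label{s_rank}

The tensors in Lemma \ref{l_gap} have small minimal norm, but their rank may be an enormous power of the reciprocal of that norm. In this section we show that, once it is tensored with the projection $P$, any average of elementary tensors of contractions has a good approximation of low rank.

The products $X_i\Omega X_j$ in the proof are modelled on the zig-zag product of Reingold, Vadhan and Wigderson \cite{rvw}. The signed sum is the one that defines Smolyak's quadrature formulas \cite{sm}. Differences of samplers of varying accuracy were used in a similar spirit by Braverman, Cohen and Garg \cite{bcg}.

We identify $M_K(\cl A)\otimes M_K(\cl B)$ with $(M_K\otimes M_K)\otimes(\cl A\otimes\cl B)$. Then $P\otimes t$ has the same minimal and maximal norms as $t$.

\begin{thm}\label{th_rank}
Let $\cl A$ and $\cl B$ be C*-algebras, let $a_1,\dots,a_K\in\cl A$ and $b_1,\dots,b_K\in\cl B$ be contractions, and set $t=\frac1K\sum_i a_i\otimes b_i$. For every $s\ge1$ there is $z\in M_K(\cl A)\otimes M_K(\cl B)$ such that
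\[
\rank z\le 3s\,2^s\qquad\text{and}\qquad\|z-P\otimes t\|_{\max}\le 6C_0^2\,s\,2^{-s/2}.
\]
Moreover, $z\in M_K(\sspp\{a_i\})\otimes M_K(\sspp\{b_i\})$.
\end{thm}

\begin{proof}
Let
\[
\Omega=\diag(a_1,\dots,a_K)\otimes\diag(b_1,\dots,b_K).
\]
This is an elementary tensor of norm at most one. Since $P(E_{i,i}\otimes E_{j,j})P=\delta_{ij}P/K$, we have $P\Omega P=P\otimes t$.

By Theorem \ref{th_qe}, for $0\le j\le s$ we can choose $X_j\in M_K\otimes M_K$ with
\[
\rank X_j\le2^j,\qquad X_j=P+D_j,\qquad\|D_j\|\le C_02^{-j/2}.
\]
Here, as always, rank means tensor rank. Define
\[
z=\sum_{i+j=s}X_i\Omega X_j-\sum_{i+j=s-1}X_i\Omega X_j ,
\]
where $i,j\ge0$. Then $z$ lies in the stated subspace, and
\[
\rank z\le(s+1)2^s+s2^{s-1}\le3s2^s.
\]

Substitute $X_j=P+D_j$ and expand. The term $P\Omega P$ occurs with coefficient $(s+1)-s=1$. For $j<s$, each of the terms $D_j\Omega P$ and $P\Omega D_j$ occurs once in each sum, and cancels. Thus
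\[
z-P\Omega P=D_s\Omega P+P\Omega D_s+\sum_{i+j=s}D_i\Omega D_j-\sum_{i+j=s-1}D_i\Omega D_j .
\]
The maximal norm of the right hand side is at most
\[
\big(2C_0+(s+1)C_0^2+\sqrt2\,sC_0^2\big)2^{-s/2}\le6C_0^2\,s\,2^{-s/2}.\qedhere
\]
\end{proof}

Let $\cl P_{K,L}\subseteq M_K(C^*(F_m))$ be the space of matrices whose entries are linear combinations of words of length at most $L$.

\begin{cor}\label{c_y}
There are constants $s_0$ and $C_1$ such that, for every $s\ge s_0$, there exist $K$ and $L$ with $\dim\cl P_{K,L}\le2^{C_1s}$ and a self-adjoint $y\in\cl P_{K,L}\otimes\cl P_{K,L}$ with
\[
\rank y\le6s\,2^s,\qquad\|y\|_{\max}\ge\tfrac12,\qquad\|y\|_{\min}\le7C_0^2\,s\,2^{-s/2}.
\]
The norms are computed in the tensor square of $M_K(C^*(F_m))$.
\end{cor}

\begin{proof}
Let $k$ be the least positive integer with $\theta^k\le2^{-s/2}$. Take $a_1,\dots,a_K$ from Lemma \ref{l_gap}, and set $b_i=\bar a_i$ and $L=k\ell$. Since $k=O(s)$, we have
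\[
\dim\cl P_{K,L}\le N^{2k}(2m+1)^{k\ell}\le2^{C_1s}
\]
for a suitable $C_1$.

Let $t$ and $z$ be as in Theorem \ref{th_rank}, and put $y=(z+z^*)/2$. The bounds on the rank and on the minimal norm follow at once. Since the $\pi(a_i)$ are unitary, $t$ fixes the vector $1\in L^2(\cl M,\tau)$ under the action (\ref{eq_action}). Hence $\|(t+t^*)/2\|_{\max}=1$, and so $\|y\|_{\max}\ge1-6C_0^2s2^{-s/2}$. This is at least $1/2$ for large $s$.
\end{proof}

\section{OSLLP and Finite Dimensional Subsystems}

The OSLLP does not pass to operator subsystems. We now describe a family of subsystems of $M_K(C^*(F_m))$ that do have it, and whose dimensions are easy to estimate. The first half of the proof is the truncated GNS construction familiar from non-commutative sums of squares; see McCullough \cite{mc}.

For a subspace $E$ of an algebra, we write $E^j$ for the span of the products of $j$ elements of $E$, with $E^0=\bb C1$.

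\begin{prop}\label{p_llp}
Let $E\subseteq\cl P_{K,L}$ be a subspace containing $1$, and let $R\ge1$. Set
\[
V=\sspp(\cl P_{K,L}E^{R-1})\qquad\text{and}\qquad\cl S=\sspp(V^*V).
\]
Then the operator system $\cl S\subseteq M_K(C^*(F_m))$ has the OSLLP.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_r$ be a basis of $V$ that is orthonormal for the canonical trace $\tau_0$ of $M_K(C^*(F_m))$. We first show that a linear map $\phi:\cl S\to\cl B(H)$ is completely positive as soon as the single matrix $(\phi(v_i^*v_j))_{i,j}$ is positive.

Under this assumption,
\[
\langle v\otimes\xi,w\otimes\eta\rangle=\langle\phi(w^*v)\xi,\eta\rangle
\]
defines a positive semidefinite form on $V\otimes H$. Let $H_1$ be the associated Hilbert space. Left multiplication gives a unital representation of $M_K$ on $H_1$. For a generator $g$ of $F_m$, the rule $v\otimes\xi\mapsto gv\otimes\xi$, for $v\in V\cap g^{-1}V$, preserves the form. It defines a partial isometry $T_g$ that commutes with $M_K$. The unitaries
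\[
\begin{pmatrix}T_g&1-T_gT_g^*\\1-T_g^*T_g&-T_g^*\end{pmatrix},
\]
together with the diagonal action of $M_K$, give a representation $\rho$ of $M_K(C^*(F_m))$ on $H_1\oplus H_1$. Identifying $H_1$ with the first summand, we have $\rho(g^{\pm1})(v\otimes\xi)=g^{\pm1}v\otimes\xi$ whenever $v$ and $g^{\pm1}v$ both lie in $V$.

By induction on word length, $\rho(b)(v\otimes\xi)=bv\otimes\xi$ for $b\in\cl P_{K,L}$ and $v\in E^{R-1}$. Since $1\in E\subseteq\cl P_{K,L}$, a second induction gives $\rho(v)(1\otimes\xi)=v\otimes\xi$ for all $v\in V$. Hence $\phi(x)=W^*\rho(x)W$ for $x\in\cl S$, where $W\xi=1\otimes\xi$, and $\phi$ is completely positive.

Now let $\phi:\cl S\to\cl A/\cl I$ be ucp, and let $\psi_0:\cl S\to\cl A$ be a self-adjoint linear lifting. The negative part $G_-$ of the matrix $G=(\psi_0(v_i^*v_j))_{i,j}$ belongs to $M_r(\cl I)$. Setting $e=r\sum_i(G_-)_{i,i}\in\cl I$, we have $G_-\le I_r\otimes e$. The map $\psi=\psi_0+\tau_0(\cdot)e$ is again a lifting of $\phi$, and
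\[
(\psi(v_i^*v_j))_{i,j}=G+I_r\otimes e\ge0 .
\]
By the first part of the proof, $\psi$ is completely positive.
\end{proof}

\section{The Size of the Failure of the Kirchberg Conjecture}\label{s_main}

We can now prove the quantitative version of \cite[Theorem 9.1]{kptt2}.

\begin{thm}\label{th_main}
There is a numerical constant $c>0$ such that, for all $n\ge2$,
\[
c\,\frac{\sqrt n}{(\log n)^{3/2}}\le\Lambda(n)\le\sqrt n .
\]
The lower bound is attained by tensors in $C^*(F_\infty)\otimes C^*(F_\infty)$.
\end{thm}

\begin{proof}
The upper bound is Proposition \ref{p_upper}. Since the ratio of the norms is always at least one, we may assume that $n$ is large. Let $s$ be the largest integer with $6s2^s\le n$. Then $s\le\log_2n$ and $n\le24s2^s$. Let $y\in\cl P_{K,L}\otimes\cl P_{K,L}$ be given by Corollary \ref{c_y}.

Choose a surjective $*$-homomorphism $q:C^*(F_\infty)\to M_K(C^*(F_m))$. Since $M_K(C^*(F_m))$ has the OSLLP, there is a ucp map $\psi:\cl P_{K,L}\to C^*(F_\infty)$ such that $q\circ\psi$ is the inclusion. Set $z=(\psi\otimes\psi)(y)$. Then $\rank z\le n$ and $\|z\|_{\min}\le\|y\|_{\min}$. Since $(q\otimes q)(z)=y$, we also have $\|z\|_{\max}\ge\|y\|_{\max}$. Therefore
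\[
\frac{\|z\|_{\comm}}{\|z\|_{\min}}\ge\frac{2^{s/2}}{14C_0^2\,s}\ge\frac{\sqrt n}{70\,C_0^2\,(\log_2n)^{3/2}}.\qedhere
\]
\end{proof}

Roydor \cite[Theorem A.mb]{ro} proves that if $\cl A$ is a separable non-nuclear C*-algebra with the lifting property, then there are ucp maps $\phi_j:C^*(F_\infty)\to\cl A$ and $\psi_j:\cl A\to C^*(F_\infty)$ such that $\psi_j\circ\phi_j$ tends to the identity in the point-norm topology. Combining this with Theorem \ref{th_main} gives a dichotomy.

\begin{cor}
Let $\cl A$ be a separable C*-algebra with the lifting property. Then either $\cl A$ is nuclear, or for every $n\ge2$ there is a non-zero $z\in\cl A\otimes\cl A$ of rank at most $n$ with
\[
\|z\|_{\max}\ge\frac{c\sqrt n}{2(\log n)^{3/2}}\,\|z\|_{\min}.
\]
\end{cor}

\begin{proof}
Suppose that $\cl A$ is not nuclear. Let $z_0$ be the tensor given by Theorem \ref{th_main}, and set $z_j=(\phi_j\otimes\phi_j)(z_0)$. Then $\|z_j\|_{\min}\le\|z_0\|_{\min}$, while
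\[
\|z_j\|_{\max}\ge\|(\psi_j\otimes\psi_j)(z_j)\|_{\max}\longrightarrow\|z_0\|_{\max}.
\]
Take $z=z_j$ for large $j$.
\end{proof}

To obtain finite dimensional operator systems we pass to powers of the tensor in Corollary \ref{c_y}. The dimension of $\cl P_{K,L}$ then enters as a factor that does not depend on the power.

\begin{thm}\label{th_fd}
There is a constant $C$ such that, for all $n\ge3$,
\[
\sqrt n\,\exp\big(-C\sqrt{\log n\,\log\log n}\,\big)\le\Lambda_0(n)\le\sqrt n .
\]
\end{thm}

\begin{proof}
Again, only the lower bound for large $n$ requires proof. Fix $s\ge s_0$ and $R\ge1$, and let $y$ be as in Corollary \ref{c_y}. There is a subspace $E\subseteq\cl P_{K,L}$ with $1\in E$, $y\in E\otimes E$ and $\dim E\le13s2^s$. Let $V$ and $\cl S$ be as in Proposition \ref{p_llp}. Then $\cl S$ has the OSLLP and
\begin{equation}\label{eq_dim}
\log_2\dim\cl S\le2C_1s+2R\big(s+\log_2(13s)\big).
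\end{equation}

Since $y^R\in V\otimes V$, the tensor $z=y^{2R}$ belongs to $\cl S\otimes\cl S$. As $y$ is self-adjoint, injectivity of $\min$ gives $\|z\|_{\min}=\|y\|_{\min}^{2R}$, and functoriality of $\comm$ gives $\|z\|_{\comm}\ge\|y\|_{\max}^{2R}$. Hence
\begin{equation}\label{eq_ratio}
\log_2\frac{\|z\|_{\comm}}{\|z\|_{\min}}\ge Rs-2R\log_2(14C_0^2s).
\end{equation}

Put $x=\log_2n$ and $s=\lceil\sqrt{x\log x}\,\rceil$. Let $R$ be the largest integer for which the right hand side of (\ref{eq_dim}) is at most $x$. For large $n$ we have $1\le R\le x/s$ and $2Rs\ge x-O(s+R\log s)$. The right hand side of (\ref{eq_ratio}) is therefore at least $x/2-O(\sqrt{x\log x})$.
\end{proof}

\begin{remark}
{\rm We used \cite{mip} only to know that the factor $\cl M$ exists. Thus the proofs show directly that the conditions in \cite[Theorem 9.1]{kptt2} are equivalent to the formally much weaker condition
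\[
\liminf_{n\to\infty}\ \Lambda(n)\,(\log n)^{3/2}/\sqrt n=0.
\]}
\end{remark}

We do not know whether a logarithmic factor is really present.

\begin{question}
Is $\Lambda(n)/\sqrt n$ bounded away from zero?
\end{question}

\section{$\cl S_n$ and $(\linj,\comm)$-nuclearity}\label{s_sn}

By \cite[Section 9]{kptt2}, KC is equivalent to the $(\linj,\comm)$-nuclearity of all the operator systems $\cl S_n$. In this section we prove a weak form of that property, and then show that it cannot be improved very far.

Let $\lambda:C^*(F_n)\to C^*_r(F_n)$ be the left regular representation. We shall use three known facts about free groups.
\begin{itemize}
\item Let $y_1,\dots,y_n$ be contractions, and let $y_w$ be obtained from the reduced word $w$ by substituting $y_i$ for $g_i$ and $y_i^*$ for $g_i^{-1}$. Then $w\mapsto y_w$ extends to a ucp map on $C^*(F_n)$ (Bo\.zejko \cite{boz}).
\item A square summable positive definite function is a coefficient of $\lambda$ (Godement; see \cite[13.8.6]{di}).
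\item $C^*_r(F_n)$ is a quotient of a C*-algebra with the WEP (Kirchberg \cite{ki}; see \cite[Section 13.3]{bo}).
\end{itemize}
For $y\in\cl B(H)$, we write $\bar y$ for the corresponding operator on the conjugate Hilbert space $\bar H$.

\begin{lemma}\label{l_reduced}
Let $y_1,\dots,y_n\in\cl B(H)$ satisfy $\|\sum_i y_i\otimes\bar y_i\|_{\min}\le1/4$. Then there is a ucp map $\psi:C^*_r(F_n)\to C^*(1,y_1,\dots,y_n)$ with $\psi(\lambda(g_i))=y_i$.
\end{lemma}

\begin{proof}
Let $T=\sum_i y_i\otimes\bar y_i$. Since $\langle T(\xi\otimes\bar\xi),\eta\otimes\bar\eta\rangle=\sum_i|\langle y_i\xi,\eta\rangle|^2$, the $y_i$ are contractions. Let $\psi_0$ be the ucp map on $C^*(F_n)$ with $\psi_0(w)=y_w$.

Let $\xi$ be a unit vector. The expansion of $\langle(T+T^*)^k(\xi\otimes\bar\xi),\xi\otimes\bar\xi\rangle$ has one non-negative term for each word of length $k$, reduced or not. Therefore
\[
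\sum_{|w|=k}|\langle y_w\xi,\xi\rangle|^2\le\|T+T^*\|^k\le2^{-k}.
\]
Thus the positive definite function $w\mapsto\langle\psi_0(w)\xi,\xi\rangle$ is square summable, and so the state $\langle\psi_0(\cdot)\xi,\xi\rangle$ vanishes on $\ker\lambda$. As $\xi$ was arbitrary, $\psi_0$ factors through $C^*_r(F_n)$.
\end{proof}

\begin{thm}\label{th_sn}
Let $\cl T$ be an operator system, let $b_1,\dots,b_n\in\cl T$ be contractions, and let $z=\sum_i g_i\otimes b_i\in\cl S_n\otimes\cl T$. Then
\[
\|z\|_{\comm}^4\le4n^2\,\|z\|_{\linj}^3 .
\]
In particular, if $\|z\|_{\comm}\ge\delta n$ for some $\delta>0$, then $\|z\|_{\comm}\le(4n/\delta)^{1/3}\|z\|_{\linj}$.
\end{thm}

\begin{proof}
Set $\nu=\|z\|_{\linj}$, which we may assume is non-zero. Write $C^*_r(F_n)$ as a quotient of a C*-algebra $\cl B$ with the WEP, and lift the $\lambda(g_i)$ to contractions $v_i\in\cl B$. By functoriality and parts (3) and (4) of Lemma \ref{l_facts},
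\begin{equation}\label{eq_red}
\Big\|\sum_i\lambda(g_i)\otimes b_i\Big\|_{\max}\le\Big\|\sum_i v_i\otimes b_i\Big\|_{\max}=\Big\|\sum_i v_i\otimes b_i\Big\|_{\linj}\le\nu .
\end{equation}

Let $\phi:\cl S_n\to\cl B(H)$ and $\sigma:\cl T\to\cl B(H)$ be ucp maps with commuting ranges, and let $\xi,\eta\in H$ be unit vectors. Put $c_i=\sigma(b_i)$ and $\cl N=\sigma(\cl T)''$. Let $(\cl N,H_0,J,H_0^+)$ be a standard form of $\cl N$ \cite{ha}. Thus $J\cl NJ=\cl N'$ on $H_0$, the cone $H_0^+$ is self-dual and invariant under every $aJaJ$ with $a\in\cl N$, and every normal state is given by a vector in $H_0^+$.

Choose $\xi_0,\eta_0\in H_0^+$ that give the same states on $\cl N$ as $\xi$ and $\eta$. There are partial isometries $V,W:H_0\to H$ which intertwine the actions of $\cl N$ and satisfy $V\xi_0=\xi$ and $W\eta_0=\eta$. Then $W^*\phi(g_i)V=Jx_iJ$ for some contractions $x_i\in\cl N$.

The sesquilinear form $[a,b]=\langle aJbJ\xi_0,\eta_0\rangle$ on $\cl N$ is positive semidefinite, and $\langle\phi(g_i)c_i\xi,\eta\rangle=[c_i,x_i]$. By the Cauchy--Schwarz inequality,
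\begin{equation}\label{eq_cs}
\Big|\sum_i\langle\phi(g_i)c_i\xi,\eta\rangle\Big|^2\le\sum_i[x_i,x_i]\sum_i[c_i,c_i]\le n\,\Big\|\sum_i c_iJc_iJ\Big\|.
\end{equation}

The $\bar c_i$ are contractions, so Lemma \ref{l_facts}(4) gives
\[
\Big\|\sum_i\bar c_i\otimes c_i\Big\|_{\min}\le\|z\|_{\min}\le\nu.
\]
Hence Lemma \ref{l_reduced} applies to $y_i=Jc_iJ/(2\sqrt\nu)$. The resulting ucp map has range in $\cl N'$, so (\ref{eq_red}) yields $\|\sum_i c_iy_i\|\le\nu$. In other words, $\|\sum_i c_iJc_iJ\|\le2\nu^{3/2}$. Substituting this into (\ref{eq_cs}) and taking the supremum over $\phi,\sigma,\xi$ and $\eta$, we obtain $\|z\|_{\comm}^2\le2n\nu^{3/2}$.
\end{proof}

We next construct examples. The cancellation in Theorem \ref{th_rank} is of no use here, because the generators $g_i$ absorb signs. Instead we use a single zig-zag product and test it on pairs of projections. The splitting in the next proof goes back to Varopoulos; see \cite{pml}. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

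\begin{lemma}\label{l_layer}
Let $b_1,\dots,b_n\in\cl B(H)$ and $\gamma>0$. Suppose that
\[
\sum_i\|qb_ip\|_2^2\le\gamma(\Tr p+\Tr q)
\]
for all finite rank projections $p$ and $q$. Then $\|\sum_i g_i\otimes b_i\|_{\min}\le2\sqrt{\gamma n}$.
\end{lemma}

\begin{proof}
Represent $C^*(F_n)$ faithfully on $H'$. Consider unit vectors in $H'\otimes H$ with finite Schmidt decompositions
\[
\xi=\sum_\alpha s_\alpha f_\alpha\otimes e_\alpha,\qquad\eta=\sum_\beta t_\beta f'_\beta\otimes e'_\beta .
\]
Writing $s_\alpha t_\beta=\max(s_\alpha,t_\beta)\min(s_\alpha,t_\beta)$ and using the Cauchy--Schwarz inequality, we get $|\sum_i\langle(g_i\otimes b_i)\xi,\eta\rangle|^2\le AB$, where
\[
A=\sum_{i,\alpha,\beta}\max(s_\alpha^2,t_\beta^2)\,|\langle g_if_\alpha,f'_\beta\rangle|^2,\qquad
B=\sum_{i,\alpha,\beta}\min(s_\alpha^2,t_\beta^2)\,|\langle b_ie_\alpha,e'_\beta\rangle|^2 .
\]
Bessel's inequality gives $A\le2n$. For $r>0$, let $p_r$ and $q_r$ be the projections onto $\sspp\{e_\alpha:s_\alpha^2>r\}$ and $\sspp\{e'_\beta:t_\beta^2>r\}$. Then
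\[
B=\int_0^\infty\sum_i\|q_rb_ip_r\|_2^2\,dr\le\gamma\int_0^\infty(\Tr p_r+\Tr q_r)\,dr=2\gamma.\qedhere
\]
\end{proof}

\begin{lemma}\label{l_orth}
Let $y_1,\dots,y_d$ be positive contractions of finite rank, and let $q$ be a finite rank projection. Then
\[
\sum_i\Tr(qy_i)\le\Tr q+\Big(\Tr q\,\sum_{i\ne j}\Tr(y_iy_j)\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Y=V|Y|$ be the polar decomposition of the row $Y=(y_1^{1/2},\dots,y_d^{1/2})$, and put $q'=V^*qV$. The left hand side equals $\Tr(qYY^*)=\Tr(q'Y^*Y)$. The diagonal part of $Y^*Y$ is a contraction, and its off-diagonal part has squared Hilbert--Schmidt norm $\sum_{i\ne j}\Tr(y_iy_j)$. Since $\|q'\|_2^2\le\Tr q'\le\Tr q$, the inequality follows.
\end{proof}

\begin{thm}\label{th_mu}
Let $\mu(n)$ be the infimum of $\|\sum_i g_i\otimes b_i\|_{\linj}$ over all operator systems $\cl T$ and all contractions $b_1,\dots,b_n\in\cl T$ with $\|\sum_i g_i\otimes b_i\|_{\comm}=n$. Then
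\[
(n/2)^{2/3}\le\mu(n)\le6C_0\,n^{3/4}.
\]
\end{thm}

\begin{proof}
The lower bound follows from Theorem \ref{th_sn}. For the upper bound, let $d=\lceil\sqrt n\,\rceil$, and take $a_1,\dots,a_K$ from Lemma \ref{l_gap}. We choose $k$ so large that
\[
10\,\theta^{2k}\log K\le d^{-2}\qquad\text{and}\qquad K^3>4d^2 .
\]

Each entry $u$ of a Haar unitary in $M_K$ satisfies $\bb P(|u|^2>x)=(1-x)^{K-1}$ for $0\le x\le1$. Hence $\bb P(|u|^2>10K^{-1}\log K)\le K^{-5}$. By Theorem \ref{th_qe}, Markov's inequality and a union bound over at most $2d^2K^2$ entries, there are unitaries $U_1,\dots,U_d\in M_K$ such that:
\begin{itemize}
\item[(a)] $X=\frac1d\sum_iU_i\otimes\bar U_i$ satisfies $\|X-P\|\le2C_0/\sqrt d$;
\item[(b)] for $i\ne j$, every entry $u$ of $U_i^*U_j$ and of $U_iU_j^*$ satisfies $|u|^2\le10K^{-1}\log K$.
\end{itemize}

Let $\cl T=M_K(C^*(F_m))$, and set
\[
W=\diag(a_1,\dots,a_K),\qquad\Omega=W\otimes\bar W,\qquad b_{i,j}=U_iWU_j .
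\]
Represent $C^*(F_m)$ faithfully on $H$, and let $\cl T\otimes\cl T$ act on the Hilbert--Schmidt operators on $\bb C^K\otimes H$ by (\ref{eq_action}). Then $X$, $\Omega$ and $P$ preserve positivity, and $Ph=I_K\otimes h_0$, where $h_0$ is the normalized partial trace of $h$.

Let $p$ and $q$ be finite rank projections on $\bb C^K\otimes H$. We have
\[
X\Omega X=(X-P)\Omega(X-P)+X\Omega P+P\Omega X-P\Omega P,
\]
and $\langle P\Omega Pp,q\rangle\ge0$. So (a) gives
\begin{equation}\label{eq_split}
\langle X\Omega Xp,q\rangle\le\frac{4C_0^2}{d}\sqrt{\Tr p\,\Tr q}+\langle X\Omega Pp,q\rangle+\langle X^*\Omega^*Pq,p\rangle .
\end{equation}

Write $Pp=I_K\otimes p_0$. Then $X\Omega Pp=\frac1d\sum_iy_i$, where the operators $y_i=U_iW(Pp)W^*U_i^*$ are positive contractions of finite rank. For $i\ne j$,
\[
\Tr(y_iy_j)=\sum_{\alpha,\beta}|(U_i^*U_j)_{\alpha,\beta}|^2\,\Tr(a_\alpha p_0a_\alpha^*\,a_\beta p_0a_\beta^*).
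\]
Every trace on the right is non-negative. Using (b) and then Lemma \ref{l_gap}(3), we obtain
\[
\Tr(y_iy_j)\le\frac{10\log K}{K}\Big\|\sum_\alpha a_\alpha p_0a_\alpha^*\Big\|_2^2
\le10\,\theta^{2k}(\log K)\,K\|p_0\|_2^2\le\frac{\Tr p}{d^2},
\]
since $K\|p_0\|_2^2=\|Pp\|_2^2\le\Tr p$. By Lemma \ref{l_orth},
\[
\langle X\Omega Pp,q\rangle\le\frac1d\big(\Tr q+\sqrt{\Tr p\,\Tr q}\,\big).
\]
The same argument, with $U_i^*$ and $a_\alpha^*$ in place of $U_i$ and $a_\alpha$, bounds the last term of (\ref{eq_split}) by $\frac1d(\Tr p+\sqrt{\Tr p\,\Tr q})$. Altogether,
\[
\sum_{i,j}\|qb_{i,j}p\|_2^2=d^2\langle X\Omega Xp,q\rangle\le4C_0^2\,d\,(\Tr p+\Tr q).
\]

Keep any $n$ of the $d^2$ contractions $b_{i,j}$, call them $b_1,\dots,b_n$, and let $z=\sum_i g_i\otimes b_i$. Since $\cl T$ has the OSLLP and $d\le2\sqrt n$, Lemmas \ref{l_facts}(2) and \ref{l_layer} give
\[
\|z\|_{\linj}=\|z\|_{\min}\le4C_0\sqrt{dn}\le6C_0\,n^{3/4}.
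\]

Finally, applying $\pi$ entrywise sends each $b_i$ to a unitary $u_i\in M_K(\cl M)$. Let $\cl T$ act on $L^2(M_K(\cl M))$ by left multiplication, and let $g_i$ act by right multiplication by $u_i^*$. These actions commute, and every $g_i\otimes b_i$ fixes the vector $1$. Thus $\|z\|_{\comm}=n$.
\end{proof}

In particular, for a suitable $\cl T$ with the OSLLP, the identity map from $\cl S_n\otimes_{\linj}\cl T$ to $\cl S_n\otimes_{\comm}\cl T$ has norm at least $n^{1/4}/(6C_0)$. Theorem \ref{th_sn} does not bound this norm by a multiple of $n^{1/3}$, because it gives nothing beyond Proposition \ref{p_upper} when $\delta$ is as small as $n^{-1/2}$.

\begin{question}
What is the order of growth of $\mu(n)$? Is there an $\alpha<1/2$ such that the identity map from $\cl S_n\otimes_{\linj}\cl T$ to $\cl S_n\otimes_{\comm}\cl T$ has norm $O(n^\alpha)$, uniformly in $\cl T$?
\end{question}

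\end{document}
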